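\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bM}{\partial M}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\inte}{int}

\title[X-ray tomography with bounded measurable metrics]{X-ray tomography on simple manifolds with bounded measurable metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{X-ray tomography, non-smooth geometry, Pestov identity, branching geodesics}
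\subjclass[2010]{44A12, 53C22, 53C23, 53C65}

\begin{document}

\begin{abstract}
We prove that injectivity of the geodesic X-ray transform on a simple Riemannian manifold requires neither differentiability nor continuity of the metric tensor.
In every dimension $n\ge2$ the transform is injective on functions and solenoidally injective on one-forms that are continuous and have exterior derivative in $L^{2n/(n+1)}$.
Simplicity is expressed by a single Lipschitz inequality for shortest paths.
It holds on the simple $C^{1,1}$ manifolds of Ilmavirta and Kykk\"anen and for all $\mathrm{CAT}(0)$ metrics on a ball that are bi-Lipschitz equivalent to the Euclidean one.
Geodesics may branch and the boundary need not be convex.
\end{abstract}

\maketitle

\section{Introduction}

Does X-ray tomography need a geodesic flow?
Ilmavirta and Kykk\"anen~\cite[Theorem~1]{IK23} proved that on a simple manifold with a $C^{1,1}$ metric the geodesic X-ray transform is injective on Lipschitz functions, and solenoidally injective on Lipschitz one-forms that vanish on the boundary.
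Below~$C^{1,1}$ an initial velocity need not determine a geodesic~\cite{Har50}, and for this reason~$C^{1,1}$ has been regarded as the natural limit of the theory.
However, a measurement is labelled by a source and a receiver.
The shortest path between them can be unique and stable even when the geodesic equation cannot be written down.

We show that this stability is enough for injectivity in all dimensions.
Our assumption is that any two constant speed shortest paths $\gamma,\sigma\colon[0,1]\to M$ with $\gamma(0)=\sigma(0)$ satisfy
\begin{equation}
\label{eq:simple}
\rho(\gamma(t),\sigma(t))\le\Lambda t\,\rho(\gamma(1),\sigma(1))
\quad\text{for all }t\in[0,1],
\end{equation}
where~$\rho$ is the distance and~$\Lambda$ is a constant.
The metric tensor may be discontinuous; see definitions~\ref{def:manifold} and~\ref{def:simple}.
For a function~$f$, a one-form~$h$ and $a,b\in\bM$ we let
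\begin{equation}
I(f,h)(b,a)\coloneqq\int_{\gamma_{ab}}(f\,\der s+h),
\end{equation}
where~$\gamma_{ab}$ is the shortest path from~$a$ to~$b$.
In the whole article the dimension is $n\ge2$ and $p\coloneqq 2n/(n+1)$.

\begin{theorem}
\label{thm:injectivity}
Let $(M,g)$ be a simple~$L^\infty$ manifold as in definition~\ref{def:simple}.
\begin{enumerate}[(1)]
\item\label{it:inj}
Let~$f$ be a continuous function and~$h$ a continuous one-form on~$M$ with $\der f,\der h\in L^p(M)$.
Then $I(f,h)=0$ if and only if $f=0$ and $h=\der\phi$ for some $\phi\in C^1(M)$ with $\phi|_{\bM}=0$.
\item\label{it:stab}
If~$f$ and~$h$ are Lipschitz, then so is $I(f,h)$, and
\begin{equation}
\norm{f}_{L^2(M)}^2\le C\int_{\bM\times\bM}\frac{\abs{\nabla I(f,h)(b,a)}^2}{\abs{a-b}^{n-2}}\,\der b\,\der a.
\end{equation}
Here~$C$ depends only on~$n$ and the constants in~\eqref{eq:simple} and~\eqref{eq:bilip}.
\end{enumerate}
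\end{theorem}

The second theorem shows that theorem~\ref{thm:injectivity} contains the result of~\cite{IK23} and that~\eqref{eq:simple} means the usual thing in smooth geometry.
It also supplies rough examples.

\begin{theorem}
\label{thm:simplicity}
Let $M\subseteq\R^n$ be the closed unit ball.
\begin{enumerate}[(1)]
\item\label{it:c11}
A simple~$C^{1,1}$ manifold $(M,g)$ in the sense of~\cite{IK23} is a simple~$L^\infty$ manifold.
Its non-trivial maximal geodesics are exactly the shortest paths between distinct boundary points.
\item\label{it:smooth}
If~$g$ is smooth and~$\bM$ is strictly convex, then $(M,g)$ is a simple~$L^\infty$ manifold if and only if it is simple in the classical sense.
\item\label{it:cat}
Any $\mathrm{CAT}(0)$ metric on~$M$ that is bi-Lipschitz equivalent to the Euclidean one defines a simple~$L^\infty$ manifold.
\item\label{it:limit}
If continuous Riemannian metrics~$g_k$ satisfy~\eqref{eq:simple} with a common constant~$\Lambda$ and converge uniformly to a Riemannian metric~$g$, then~$g$ satisfies~\eqref{eq:simple} with the same constant.
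\end{enumerate}
\end{theorem}

In particular the assumption $h|_{\bM}=0$ of~\cite{IK23} can be dropped, as was expected in~\cite[Remark~3]{IK23}.
In the setting of that article the unknowns need not even be bounded.

\begin{corollary}
\label{cor:c11}
Let $(M,g)$ be a simple~$C^{1,1}$ manifold, and let the function~$f$ and the one-form~$h$ be in $W^{1,p}(M)$.
If $f\,\der s+h$ integrates to zero over almost every maximal geodesic, then $f=0$ and $h=\der\phi$ with $\phi\in W^{2,p}(M)\cap W^{1,p}_0(M)$.
\end{corollary}

\begin{remark}
Inequality~\eqref{eq:simple} is a quantitative form of the absence of conjugate points, and it replaces the coercivity of the index form assumed in~\cite{IK23}.
We do not prove theorem~\ref{thm:injectivity} assuming only uniqueness of shortest paths.
Nor do we reach general~$L^2$ functions, even when the metric is~$C^{1,1}$.
\end{remark}

\subsection{Related results}

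On smooth simple manifolds injectivity goes back to Mukhometov~\cite{Muk77} in dimension two and to Bernstein and Gerver~\cite{BG78} and Mukhometov and Romanov~\cite{MR78} in higher dimensions.
One-forms were treated in~\cite{AR97}.
See~\cite{PSU23} for a modern account and~\cite{Iva13} for a related approach through volumes.
The early papers label geodesics by their end points, and so do we.
In smooth geometry our Pestov identity (lemma~\ref{lma:pestov}) and the resulting stability estimate are the classical ones.

The work closest to ours is~\cite{IK23}.
It was extended to tensor fields in non-positive curvature in~\cite{IK24}, again for~$C^{1,1}$ metrics.
Spherically symmetric piecewise~$C^{1,1}$ metrics were studied in~\cite{dHI17}.
Rougher unknowns have been handled at the price of smoother metrics.
The transform is injective on~$L^2$ when $g\in C^{n+8}$~\cite{IKL23}, and on~$L^q$ for $1<q<\infty$ when $g\in C^{5,\alpha}$~\cite{KMS26}.

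Two observations let us dispense with derivatives of the metric.
First, when geodesics are labelled by a boundary point, it is enough to mollify in that point alone.
The direction of a geodesic is Lipschitz in this variable, so the commutator argument of Friedrichs~\cite{Fri44} applies.
Second, the positivity usually obtained from Jacobi fields follows from a degree argument, which tolerates branching.
We note that~\eqref{eq:simple} with $\Lambda=1$ is Busemann's convexity condition, and that the expression in~\eqref{eq:fourpoint} below was used by Berg and Nikolaev~\cite{BN08} to characterize $\mathrm{CAT}(0)$ spaces.

\subsection{Preliminaries}
\label{subsec:prelim}

Here we introduce the objects needed to state the lemmas.
Their basic properties are proved in section~\ref{sec:foundations}.

As in~\cite{IK23}, the manifold~$M$ is the closed unit ball of~$\R^n$.
Norms without a subscript are Euclidean.
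Null sets are taken with respect to the Lebesgue measure on~$M$ and the surface measure on~$\bM$ unless another measure is named.

\begin{definition}[$L^\infty$ manifold]
\label{def:manifold}
Let~$\rho$ be a length metric on~$M$ such that
\begin{equation}
\label{eq:bilip}
K^{-1}\abs{x-y}\le\rho(x,y)\le K\abs{x-y}
\end{equation}
for some $K\ge1$.
Suppose that for almost every $x\in M$ there is an inner product~$g(x)$ with
\begin{equation}
\label{eq:riem}
\rho(x,y)=\abs{y-x}_{g(x)}+o(\abs{y-x})\quad\text{as }y\to x.
\end{equation}
Then we call $(M,g)$, together with~$\rho$, an \emph{$L^\infty$ manifold}.
\end{definition}

The tensor~$g$ is then bounded, measurable and uniformly positive definite.
Every continuous Riemannian metric with its usual distance is an example.
By a \emph{geodesic} we mean a constant speed shortest path $[0,1]\to M$.
In the proofs, solutions of the geodesic equation of a~$C^{1,1}$ metric are called \emph{trajectories}.

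\begin{definition}[Simple $L^\infty$ manifold]
\label{def:simple}
An~$L^\infty$ manifold is \emph{simple} if there is $\Lambda\ge1$ so that~\eqref{eq:simple} holds for any two geodesics with the same starting point.
\end{definition}

On a simple~$L^\infty$ manifold there is exactly one geodesic~$\gamma_{xy}$ from~$x$ to~$y$, and the map $(x,y,t)\mapsto\gamma_{xy}(t)$ is Lipschitz.
The letter~$C$ denotes constants depending only on~$n$,~$K$ and~$\Lambda$ unless we say otherwise.

The product $M\times\bM$ takes the place of the sphere bundle.
We denote its points by $(x,a)$ and split the exterior derivative as $\der=\der_x+\der_a$.
When~$x$ is restricted to~$\bM$, we call it~$b$ and write~$\der_b$.
We let
\begin{equation}
\theta\coloneqq\der_x\rho
\quad\text{and}\quad
\Omega\coloneqq\der_a\der_x\rho,
\end{equation}
and on $\bM\times\bM$ the letter~$\Omega$ stands for $\der_a\der_b\rho$.
In both cases~$\Omega$ is given off the diagonal by a measurable form with
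\begin{equation}
\label{eq:omega}
\abs{\Omega}\le C\abs{x-a}^{-1}.
\end{equation}
The \emph{Liouville measure} is the finite measure $\mu\coloneqq\abs{\theta\wedge\Omega^{n-1}}/(n-1)!$ on $M\times\bM$.
Its density may vanish on large sets when geodesics branch.

The integral function of a pair $(f,h)$ is
\begin{equation}
u(x,a)\coloneqq\int_{\gamma_{ax}}(f\,\der s+h),
\end{equation}
and its restriction to $\bM\times\bM$ is $w\coloneqq I(f,h)$.
When~$u$ is Lipschitz, we define
\begin{equation}
\beta=\beta(f,h)\coloneqq\der_xu-f\theta-h.
\end{equation}
This is a covector at~$x$ for almost every $(x,a)$, and its~$L^2(\mu)$ norm is computed with~$g(x)$.

Finally we recall the definition used in~\cite{IK23}.
Let $g\in C^{1,1}(M)$.
Let~$X$ be the generator of the geodesic flow on the sphere bundle~$SM$, and let~$\tau$ be the exit time.
Let~$N$ be the bundle over~$SM$ with fibers~$v^\perp$, and write $RW=R(W,v)v$.
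The space $H^1_0(N,X)$ is the completion of the~$C^1$ sections of~$N$ with zero boundary values in the norm $\norm{W}_{L^2}+\norm{XW}_{L^2}$.
The manifold is \emph{simple~$C^{1,1}$} if it has these three properties:
\begin{enumerate}[label=B\arabic*:,ref=B\arabic*]
\item\label{b1} For some $\eps>0$ every $W\in H^1_0(N,X)$ satisfies $\norm{XW}_{L^2}^2-(RW,W)_{L^2}\ge\eps\norm{W}_{L^2}^2$.
\item\label{b2} Between any two points there is exactly one trajectory running through $\inte M$, and its length is a continuous function of the two points.
\item\label{b3} $\tau^2$ is a Lipschitz function on~$SM$.
\end{enumerate}

\section{Proof of theorem~\ref{thm:injectivity}}
\label{sec:main}

We deduce the theorem from three lemmas, which are proved in section~\ref{sec:lemmas}.
In all of them $(M,g)$ is a simple~$L^\infty$ manifold.
We denote the area of the unit sphere of~$\R^n$ by~$\omega$.

\begin{lemma}[Pestov identity]
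\label{lma:pestov}
If~$f$ and~$h$ are Lipschitz, then~$u$ is Lipschitz and
\begin{equation}
\label{eq:pestov}
(n-1)\omega\int_Mf^2\,\der V_g+\norm{\beta}_{L^2(\mu)}^2
=\kappa_n\int_{\bM\times\bM}\der_bw\wedge\der_aw\wedge\Omega^{n-2},
\end{equation}
where $\kappa_n=\pm1/(n-2)!$ depends only on~$n$.
\end{lemma}

\begin{lemma}[Estimates for the integral function]
\label{lma:estimates}
\leavevmode
\begin{enumerate}[(1)]
\item\label{it:beta}
For smooth~$f$ and~$h$ we have $\norm{\beta}_{L^2(\mu)}\le C(\norm{\der f}_{L^p}+\norm{\der h}_{L^p})$.
\item\label{it:bdy}
Let~$f_k$ and~$h_k$ be smooth.
Suppose that they converge in $L^1(\bM)$, that~$\der f_k$ and~$\der h_k$ converge in $L^1(M)$, and that $w_k\coloneqq I(f_k,h_k)$ tends to zero in measure on $\bM\times\bM$.
Then $\der_bw_k\wedge\Omega^{n-2}$ and $\der_aw_k\wedge\Omega^{n-2}$ tend to zero in $L^1(\bM\times\bM)$.
\end{enumerate}
\end{lemma}

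\begin{lemma}
\label{lma:closed}
Let~$h_k$ be smooth one-forms such that $\der h_k\to F$ in $L^p(M)$ and $\beta(0,h_k)\to0$ in $L^2(\mu)$.
Then $F=0$.
\end{lemma}

Together they give the following statement, which we also use for corollary~\ref{cor:c11}.

\begin{lemma}
\label{lma:sequence}
Let~$f_k$ and~$h_k$ be smooth.
Suppose that $f_k\to f$ in $W^{1,p}(M)$, that $h_k\to h$ in $L^1(M)$, that $\der h_k\to\der h$ in $L^p(M)$, and that~$h_k$ converges in $L^1(\bM)$.
If $I(f_k,h_k)\to0$ in measure, then $f=0$ and $\der h=0$.
\end{lemma}

\begin{proof}
By the Sobolev embedding and the trace theorem,~$f_k$ converges in $L^2(M)$ and in $L^1(\bM)$.
By lemma~\ref{lma:estimates}\ref{it:beta} the forms $\beta_k\coloneqq\beta(f_k,h_k)$ have a limit~$\beta_\infty$ in $L^2(\mu)$.
Polarization of~\eqref{eq:pestov} gives
\begin{multline}
(n-1)\omega\int_Mf_kf_l\,\der V_g+(\beta_k,\beta_l)_{L^2(\mu)}\\
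=\frac{\kappa_n}{2}\int_{\bM\times\bM}(\der_bw_k\wedge\der_aw_l+\der_bw_l\wedge\der_aw_k)\wedge\Omega^{n-2}.
\end{multline}
For fixed~$l$ the form~$\der w_l$ is bounded, so the right-hand side tends to zero as $k\to\infty$ by lemma~\ref{lma:estimates}\ref{it:bdy}.
Letting then $l\to\infty$ we obtain
\begin{equation}
(n-1)\omega\int_Mf^2\,\der V_g+\norm{\beta_\infty}_{L^2(\mu)}^2=0.
\end{equation}
Thus $f=0$ and $\beta_\infty=0$.
Now $\der f_k\to0$ in~$L^p$, and so $\beta(0,h_k)=\beta_k-\beta(f_k,0)\to0$.
Lemma~\ref{lma:closed} gives $\der h=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:injectivity}]
\ref{it:inj}
Suppose that $I(f,h)=0$.
Pulling back by dilations and mollifying, we find smooth~$f_k$ and~$h_k$ that converge uniformly to~$f$ and~$h$, with $\der f_k\to\der f$ and $\der h_k\to\der h$ in~$L^p$.
Then $I(f_k,h_k)\to0$ uniformly, and lemma~\ref{lma:sequence} gives $f=0$ and $\der h=0$.
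A continuous closed one-form on the ball is the differential of some $\phi\in C^1(M)$.
Since
\begin{equation}
\label{eq:ftc}
I(0,\der\phi)(b,a)=\phi(b)-\phi(a),
\end{equation}
the function~$\phi$ is constant on~$\bM$, and we subtract this constant.
The converse follows from~\eqref{eq:ftc} as well.

\ref{it:stab}
Discard the second term on the left of~\eqref{eq:pestov} and use~\eqref{eq:omega}.
\end{proof}

\section{Proof of theorem~\ref{thm:simplicity}}
\label{sec:second}

The two lemmas below are proved in section~\ref{sec:simplicity}.
The first one says that it is enough to verify~\eqref{eq:simple} for a suitable family of geodesics.

\begin{lemma}
\label{lma:selection}
Let~$g$ be a continuous Riemannian metric on~$M$ and let $x\in M$.
Suppose that for each $y\in M$ a geodesic~$\sigma_{xy}$ from~$x$ to~$y$ has been chosen so that
\begin{equation}
\label{eq:selection}
\sigma_{x,\sigma_{xy}(t)}(s)=\sigma_{xy}(st)
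\quad\text{and}\quad
\rho(\sigma_{xy}(t),\sigma_{xz}(t))\le\Lambda t\rho(y,z)
\end{equation}
for all $y,z\in M$ and $s,t\in[0,1]$.
Then no other geodesics start from~$x$.
\end{lemma}

\begin{lemma}
\label{lma:c11}
On a simple~$C^{1,1}$ manifold a trajectory can meet~$\bM$ only at its ends.
Moreover, one can choose for all $x,y\in M$ a trajectory~$\sigma_{xy}$ from~$x$ to~$y$ which is a geodesic, so that~\eqref{eq:selection} holds with a constant~$\Lambda$ independent of~$x$.
\end{lemma}

\begin{proof}[Proof of theorem~\ref{thm:simplicity}]
\ref{it:c11}
By lemmas~\ref{lma:selection} and~\ref{lma:c11} the curves~$\sigma_{xy}$ are the only geodesics and they satisfy~\eqref{eq:simple}.
A non-trivial maximal trajectory joins two boundary points through the interior, so by~\ref{b2} it is one of the curves~$\sigma_{ab}$.
Conversely, each~$\sigma_{ab}$ with distinct $a,b\in\bM$ is maximal by the first claim of lemma~\ref{lma:c11}.

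\ref{it:smooth}
A classically simple manifold is simple~$C^{1,1}$ by~\cite[Theorem~2]{IK23}, and claim~\ref{it:c11} applies.
Conversely, assume~\eqref{eq:simple} and extend~$g$ smoothly past the boundary.
By strict convexity geodesics are trajectories, and trajectories in~$M$ meet~$\bM$ only at their ends.
Dividing~\eqref{eq:simple} by~$t$ and letting $t\to0$ shows that $L_x(y)\coloneqq\dot\gamma_{xy}(0)$ is Lipschitz in~$y$.
Since $\exp_x\circ L_x$ is the identity, $\der\exp_x$ has a uniformly bounded inverse at~$L_x(y)$ for almost every~$y$, and by continuity for every~$y$.
Thus geodesics have no conjugate points.

The map~$L_x$ is continuous and injective, hence open on $\inte M$.
Therefore a trajectory from~$x$ that is shortest up to an interior point remains shortest a little longer.
Short trajectories are shortest, so all trajectories in~$M$ are.
Hence~$M$ is non-trapping and has no conjugate points, which together with strict convexity is classical simplicity~\cite[Section~3.8]{PSU23}.

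\ref{it:cat}
In a $\mathrm{CAT}(0)$ space~\eqref{eq:simple} holds with $\Lambda=1$~\cite[Proposition~II.2.2]{BH99}.
By Kirchheim's differentiability theorem~\cite{Kir94} and~\eqref{eq:bilip}, for almost every~$x$ there is a norm with
\begin{equation}
\rho(y,z)=\norm{y-z}_x+o(\abs{y-x}+\abs{z-x}).
\end{equation}
This normed space is a limit of rescalings of $(M,\rho)$, so it is $\mathrm{CAT}(0)$.
Its norm therefore comes from an inner product~\cite[Proposition~II.1.14]{BH99}, which gives~\eqref{eq:riem}.

\ref{it:limit}
The distances converge uniformly, and the maps $(x,y,t)\mapsto\gamma^k_{xy}(t)$ are uniformly Lipschitz.
Along a subsequence they converge to a family of $g$-geodesics satisfying~\eqref{eq:selection}.
Lemma~\ref{lma:selection} concludes the proof.
\end{proof}

On a simple~$C^{1,1}$ manifold the geodesic flow~$\varphi_t$ is Lipschitz and Santal\'o's formula holds (see~\cite{IK23,IK24}).
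It states that
\begin{equation}
\label{eq:santalo}
\int_{SM}\psi=\int_{\partial_{\mathrm{in}}SM}\int_0^{\tau(z)}\psi(\varphi_t(z))\,\der t\,\der\nu(z),
\end{equation}
where $\partial_{\mathrm{in}}SM$ is the set of strictly inward unit vectors on~$\bM$, and~$\nu$ is its natural measure weighted by the normal component of the vector.
In corollary~\ref{cor:c11} the words ``almost every'' refer to~$\nu$.

\begin{proof}[Proof of corollary~\ref{cor:c11}]
Approximate~$f$ and~$h$ in~$W^{1,p}$ by smooth~$f_k$ and~$h_k$.
By~\eqref{eq:santalo} there is a subsequence whose integrals tend to zero for $\nu$-almost every trajectory.
By~\ref{b3} the map taking an initial vector to the two end points is locally Lipschitz on $\{\tau>0\}$, so it sends null sets to null sets.
Its image contains all pairs of distinct boundary points.
Hence $I(f_k,h_k)\to0$ almost everywhere on $\bM\times\bM$.
Lemma~\ref{lma:sequence} gives $f=0$ and $h=\der\phi$ with $\phi\in W^{2,p}(M)$.
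Repeat the approximation with $h_k=\der\phi_k$, where the~$\phi_k$ are smooth and $\phi_k\to\phi$ in~$W^{2,p}$.
Then~\eqref{eq:ftc} shows that the trace of~$\phi$ is constant, and we subtract this constant.
\end{proof}

\begin{example}
Glue five unit squares cyclically around a vertex and take the product with $[0,1]^{n-2}$.
This is a $\mathrm{CAT}(0)$ space bi-Lipschitz equivalent to a ball, so theorem~\ref{thm:injectivity} applies.
Geodesics branch at the singular set.
The tangent cones there are not Euclidean, so the metric is not continuous in any coordinates.
\end{example}

\begin{example}
No one-sided curvature bound is implied by~\eqref{eq:simple}.
Let $0<\alpha<1$, let $x_j\in\inte M$ be distinct, and let $g=e^{2\lambda}\abs{\der x}^2$ with
\begin{equation}
\lambda(x)=\sum_j\eps_j\abs{x-x_j}^{1+\alpha},\qquad\eps\coloneqq\sum_j\abs{\eps_j}\ll1.
\end{equation}
Replace $\abs{x-x_j}$ by $(\abs{x-x_j}^2+\delta^2)^{1/2}$ to get smooth metrics.
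Their trajectories have Euclidean curvature $O(\eps)$, so they are non-trapping with strictly convex boundary.
Since $\abs{x-x_j}^{\alpha-1}$ has uniformly bounded integrals over such curves, we have $\int_\gamma\abs{R}\,\der s=O(\eps)$ uniformly in~$\delta$.
By Gr\"onwall's inequality a Jacobi field with $Y(0)=0$ and $\abs{Y'(0)}_g=1$ satisfies $t/2\le\abs{Y(t)}_g\le2t$.
Thus the smooth metrics are simple with $\Lambda=4$, and so is~$g$ by theorem~\ref{thm:simplicity}\ref{it:limit}.

The mean of~$\Delta\lambda$ over $B(x_j,r)$ is $(c\eps_j+o(1))r^{\alpha-1}$ with $c>0$.
If the points with $\eps_j>0$ and those with $\eps_j<0$ are both dense, then the scalar curvature is unbounded from above and from below on every open set.
\end{example}

\section{Directions, degrees and measures}
\label{sec:foundations}

In this section and the next, $(M,g)$ is a simple~$L^\infty$ manifold.
We now justify the claims of subsection~\ref{subsec:prelim} and find substitutes for Jacobi fields and Santal\'o's formula.

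\subsection{Lipschitz maps}

We use Rademacher's theorem, the area formula and the degree formula for Lipschitz maps freely; see~\cite{Fed69}.
By mollification, Stokes' theorem $\int_{\bM}\der\psi_1\wedge\dots\wedge\der\psi_{n-1}=0$ holds for Lipschitz functions~$\psi_j$.
The following two facts replace the chain rule for a Lipschitz map~$c$ from an $n$-manifold into~$M$.
\begin{enumerate}[label=L\arabic*:,ref=L\arabic*]
\item\label{l1}
If~$c$ and $\psi\circ c$ are differentiable at~$z$ and~$\psi$ is $\ell$-Lipschitz near~$c(z)$, then $\der(\psi\circ c)=\xi\circ\der c$ at~$z$ for some covector~$\xi$ with $\abs{\xi}\le\ell$.
Indeed, $\abs{\der(\psi\circ c)(V)}\le\ell\abs{\der c(V)}$ for every vector~$V$.
\item\label{l2}
By the area formula, $\det\der c=0$ almost everywhere on the preimage of a null set.
Hence the usual chain rule for $\psi\circ c$ with locally Lipschitz~$\psi$ holds almost everywhere on $\{\det\der c\neq0\}$.
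\end{enumerate}

\subsection{Derivatives of the distance}

\begin{lemma}
\label{lma:directions}
\leavevmode
\begin{enumerate}[(1)]
\item\label{it:log}
There is a Borel set $M_0\subseteq\inte M$ of full measure so that for $x\in M_0$ the limit
\begin{equation}
L_x(y)\coloneqq\lim_{t\to0+}\frac{\gamma_{xy}(t)-x}{t}
\end{equation}
exists uniformly in $y\in M$.
The map~$L_x$ is $C$-Lipschitz and $\abs{L_x(y)}_{g(x)}=\rho(x,y)$.
If $\rho(\cdot,y)$ is differentiable at~$x$, its $g$-gradient is $v(x,y)\coloneqq-L_x(y)/\rho(x,y)$.
\item\label{it:four}
For all $x,x',y,y'\in M$ we have
\begin{equation}
\label{eq:fourpoint}
\abs{\rho^2(x,y)-\rho^2(x,y')-\rho^2(x',y)+\rho^2(x',y')}\le C\abs{x-x'}\abs{y-y'}.
\end{equation}
\item\label{it:zeta}
For almost every $a\in\bM$ the covector $\zeta(x)\coloneqq\der_a\rho(x,a)\in T_a^*\bM$ exists for all $x\in M\setminus\{a\}$.
The map~$\zeta$ is Lipschitz near~$x$ with constant $C\abs{x-a}^{-1}$, and $\zeta(\gamma_{ax}(t))=\zeta(x)$ for $0<t\le1$.
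\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:log}
Fix a countable dense set $Q\subseteq M$.
Let~$M_0$ be a Borel set of full measure of interior points at which~\eqref{eq:riem} holds and $\rho(\cdot,y)$ is differentiable for all $y\in Q$.
Let $x\in M_0$, and suppose that $\rho(\cdot,y)$ has differential~$\xi$ at~$x$.
Then $y\ne x$, and $\abs{\xi}_g\le1$ by~\eqref{eq:riem}.
Let~$V$ be any limit point of $(\gamma_{xy}(t)-x)/t$.
By~\eqref{eq:riem} we have $\abs{V}_g=\rho(x,y)$, and $\rho(\gamma_{xy}(t),y)=(1-t)\rho(x,y)$ gives $\xi(V)=-\rho(x,y)$.
Equality in the Cauchy--Schwarz inequality forces $V=-\rho(x,y)\xi^\sharp$.
Thus the difference quotients converge on~$Q$.
They are $C$-Lipschitz in~$y$ by~\eqref{eq:simple}, so they converge uniformly on~$M$.

\ref{it:four}
The Lipschitz function $\rho^2(\cdot,y)-\rho^2(\cdot,y')$ has $g$-gradient $2L_x(y')-2L_x(y)$ at almost every~$x$.
This is bounded by $C\abs{y-y'}$, and~$M$ is convex.

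\ref{it:zeta}
For almost every~$a$, all the functions $\rho^2(x,\cdot)|_{\bM}$ with $x\in Q$ are differentiable at~$a$.
By~\eqref{eq:fourpoint} the same then holds for all $x\in M$, and the differential is $C$-Lipschitz in~$x$.
It vanishes for $x=a$.
Dividing by~$2\rho$ gives the first two claims.
If $z=\gamma_{ax}(t)$, then $\rho(x,a')-\rho(z,a')\le\rho(x,z)$ with equality at $a'=a$.
Hence $\zeta(x)=\zeta(z)$.
\end{proof}

We may now take $\theta(x,a)=v(x,a)^\flat$ for all $x\in M_0$ and $a\in\bM$.
This is a unit covector, and
\begin{equation}
\label{eq:theta-lip}
\abs{\theta(x,a)-\theta(x,a')}\le C\frac{\abs{a-a'}}{\abs{x-a}}.
\end{equation}
Off the diagonal, the distribution~$\Omega$ is given by the pointwise derivative $\der_a\theta$ and also by $-\der_x\zeta$.
On $\bM\times\bM$ it is given by $-\der_b\zeta$.
This proves~\eqref{eq:omega}.
We write $\zeta_1,\dots,\zeta_{n-1}$ for the components of~$\zeta$ in an orthonormal basis of $T_a^*\bM$.

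\subsection{Signs of Jacobians}

For $o\in M$ define $\Gamma_o\colon M\to M$ by
\begin{equation}
\Gamma_o(sb)\coloneqq\gamma_{ob}(s),\qquad s\in[0,1],\ b\in\bM.
\end{equation}
This map is Lipschitz by~\eqref{eq:simple} and fixes every boundary point.
For $x\in M_0$ let $J(x,a)$ be the signed Jacobian of the Lipschitz map $a\mapsto-v(x,a)$ from~$\bM$ to the $g(x)$-unit sphere~$S_xM$.
Both spheres are oriented as boundaries.

\begin{lemma}
\label{lma:degree}
\leavevmode
\begin{enumerate}[(1)]
\item\label{it:mult}
Let $o\in M$ and $0<t\le1$.
Almost every point of~$M$ has at most one preimage under~$\Gamma_o$, and at most one under $x\mapsto\gamma_{ox}(t)$.
\item\label{it:jac}
Let $x\in M_0$.
Then $J(x,\cdot)\ge0$ almost everywhere, and for all $\psi\in C(S_xM)$
\begin{equation}
\label{eq:degree}
\int_{\bM}\psi(-v(x,a))J(x,a)\,\der a=\int_{S_xM}\psi.
\end{equation}
\end{enumerate}
\end{lemma}

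\begin{proof}
Extend~$\Gamma_o$ to~$\R^n$ by the identity and set $H_t(z)\coloneqq(\Gamma_o(tz)-o)/t$ for $0<t<\infty$.
Let~$H_\infty$ be the identity map.
If $o\in M_0$, let also $H_0(sb)\coloneqq sL_o(b)$ for $s\ge0$ and $b\in\bM$.
These maps depend continuously on~$t$ in the topology of locally uniform convergence, including at $t=\infty$ and $t=0$.

We claim that
\begin{equation}
\label{eq:fibers}
H_t(z)=H_t(z')\text{ and }s\le t\quad\Longrightarrow\quad H_s(z)=H_s(z').
\end{equation}
We may assume that $z\neq z'$ and $0<t<\infty$.
Then~$tz$ and~$tz'$ both lie in~$M$, because~$\Gamma_o$ maps~$M$ into itself and is the identity elsewhere.
Let~$y$ be their common image.
Uniqueness of geodesics gives $\Gamma_o(sz)=\gamma_{oy}(s/t)=\Gamma_o(sz')$.
This proves~\eqref{eq:fibers} for $s>0$, and $s=0$ is obtained in the limit.

Suppose that~$H_s$ has an invertible differential at~$z$.
Then $H_s-H_s(z)$ has no zeros on a small sphere around~$z$, and its degree there is the sign of $\det\der H_s(z)$.
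By~\eqref{eq:fibers} none of the maps $H_t-H_t(z)$ with $t\in[s,\infty]$ has a zero on this sphere.
The degree is therefore~$1$.
We have shown that $\det\der H_s\ge0$ wherever~$H_s$ is differentiable.

\ref{it:mult}
The map $\Gamma_o\colon M\to M$ has degree one and is thus onto.
For almost every~$y$ it has an invertible differential at all preimages of~$y$.
Each of them contributes~$+1$ to the degree by the case $s=1$ above, so there is exactly one.
The second claim follows from surjectivity and the identity $\gamma_{o,\Gamma_o(z)}(t)=\Gamma_o(tz)$.

\ref{it:jac}
Take $o=x$.
Since $H_0(sa)=-s\rho(x,a)v(x,a)$, polar coordinates give
\begin{equation}
\label{eq:H0}
\sqrt{\det g(x)}\,\det\der H_0(sa)=\rho(x,a)^nJ(x,a),
\end{equation}
so $J\ge0$.
As~$x$ is an interior point, no~$H_t$ with $t\in[0,\infty]$ vanishes on~$\bM$.
Hence $-v(x,\cdot)$ has degree one, and~\eqref{eq:degree} is the degree formula.
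\end{proof}

\subsection{The Liouville measure}

Computing with $\Omega=\der_a\theta$ we find
\begin{equation}
\label{eq:liouville}
\theta\wedge\Omega^{n-1}=\pm(n-1)!\,J\,\der V_g\wedge\der a,
\end{equation}
where the sign depends only on~$n$.
Thus $\der\mu=J\,\der V_g\,\der a$, and by~\eqref{eq:degree} the projection of~$\mu$ to~$M$ is $\omega\,\der V_g$.
Let $\der\mu_a\coloneqq J(\cdot,a)\,\der V_g$.
Computing instead with $\Omega=-\der_x\zeta$, we see that for almost every~$a$
\begin{equation}
\label{eq:mua}
\der\mu_a=j\,\der x,\qquad j\coloneqq\abs{\det\der_x(\rho,\zeta_1,\dots,\zeta_{n-1})}\le C\abs{x-a}^{1-n}.
\end{equation}
When~$a$ is fixed, we abbreviate $\rho(x)=\rho(x,a)$ and $c_t(x)=c(x,t)\coloneqq\gamma_{ax}(t)$.
For a Borel function $\psi\ge0$ on~$M$ we let
\begin{equation}
T\psi(x,a)\coloneqq\int_{\gamma_{ax}}\psi\,\der s=\rho(x)\int_0^1\psi(c_t(x))\,\der t.
\end{equation}

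\begin{lemma}
\label{lma:measure}
\leavevmode
\begin{enumerate}[(1)]
\item\label{it:contract}
For almost every $a\in\bM$ and all $t\in(0,1]$, the differential~$\der c_t$ is invertible $\mu_a$-almost everywhere, and all Borel functions $\psi\ge0$ satisfy
\begin{equation}
\label{eq:contract}
\int_M\psi\circ c_t\,\der\mu_a\le t^{-1}\int_M\psi\,\der\mu_a.
\end{equation}
\item\label{it:hls}
All Borel functions $\psi\ge0$ satisfy $\norm{T\psi}_{L^2(\mu)}\le C\norm{\psi}_{L^p(M)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\ref{it:contract}
By lemma~\ref{lma:directions} we have $(\rho,\zeta)\circ c_t=(t\rho,\zeta)$.
Hence
\begin{equation}
tj=(j\circ c_t)\abs{\det\der c_t}
\end{equation}
almost everywhere.
Here we use~\ref{l2} where $\det\der c_t\ne0$, while~\ref{l1} shows that $j=0$ almost everywhere on $\{\det\der c_t=0\}$.
The claims follow from the area formula and lemma~\ref{lma:degree}\ref{it:mult}.

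\ref{it:hls}
Let~$D$ be the diameter of $(M,\rho)$.
Since $c_t(M)\subseteq\{\rho\le tD\}$, inequality~\eqref{eq:contract} gives for Borel functions $\chi\ge0$
\begin{equation}
\begin{split}
\int_MT\chi\,\der\mu_a
&=\int_0^1t^{-1}\int_M(\rho\chi)\circ c_t\,\der\mu_a\,\der t\\
&\le\int_M\rho\chi\int_{\rho/D}^1t^{-2}\,\der t\,\der\mu_a
\le D\int_M\chi\,\der\mu_a.
\end{split}
\end{equation}
For $\chi=\psi\,T\psi(\cdot,a)$ we have $2T\chi=(T\psi)^2$.
Therefore
\begin{equation}
\label{eq:T2}
\norm{T\psi}_{L^2(\mu)}^2\le2D\int_M\psi(x)\int_{\bM}T\psi(x,a)J(x,a)\,\der a\,\der V_g(x).
\end{equation}

Fix $x\in M_0$.
The map~$H_0$ in~\eqref{eq:H0} equals $L_x\circ\Gamma_x$ on~$M$, so $\det\der H_0\le C\abs{\det\der\Gamma_x}$ by~\ref{l1}.
With $z=sa$ we get from~\eqref{eq:H0} and lemma~\ref{lma:degree}\ref{it:mult} that
\begin{equation}
\begin{split}
\int_{\bM}T\psi\,J\,\der a
&=\sqrt{\det g(x)}\int_M\frac{\psi(\Gamma_x(z))}{\rho(x,\Gamma_x(z))^{n-1}}\det\der H_0(z)\,\der z\\
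&\le C\int_M\frac{\psi(y)}{\abs{x-y}^{n-1}}\,\der y.
\end{split}
\end{equation}
We insert this in~\eqref{eq:T2} and use the Hardy--Littlewood--Sobolev inequality
$\iint\psi(x)\psi(y)\abs{x-y}^{1-n}\,\der x\,\der y\le C\norm{\psi}_{L^p}^2$.
\end{proof}

\section{Lemmas in low regularity}
\label{sec:lemmas}

\subsection{The Pestov identity}

The identity combines an integration by parts on $M\times\bM$ with a computation on each fiber $\{x\}\times\bM$.
The first step does not involve the metric, and the second one involves it only at the point~$x$.

Let~$\mathcal A$ be the space of Lipschitz functions~$\psi$ on $M\times\bM$ for which
\begin{equation}
\abs{\psi(x,a)-\psi(x,a')-\psi(x',a)+\psi(x',a')}\le C_\psi\abs{x-x'}\abs{a-a'}.
\end{equation}
This condition says that $\der_a\der_x\psi$ is bounded.
It also implies that $\der_a\der_b\psi$ is bounded on $\bM\times\bM$.

\begin{lemma}
\label{lma:stokes}
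Every $U\in\mathcal A$ satisfies
\begin{equation}
\label{eq:stokes}
\int_{M\times\bM}\der_xU\wedge\der_a\der_xU\wedge\Omega^{n-2}
=\int_{\bM\times\bM}\der_bU\wedge\der_aU\wedge\Omega^{n-2}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove~\eqref{eq:stokes} with~$\Omega$ replaced by $\Psi=\der_a\der_x\psi$, where $\psi\in\mathcal A$.
If~$U$ and~$\psi$ are smooth, then~$\Psi$ is closed and
\begin{equation}
\der(\der_xU\wedge\der_aU\wedge\Psi^{n-2})
=(\der_a\der_xU\wedge\der_aU+\der_xU\wedge\der_a\der_xU)\wedge\Psi^{n-2}.
\end{equation}
The first term has degree~$n$ in~$a$ and vanishes, so Stokes' theorem gives the claim.

In general, compose~$U$ and~$\psi$ with the map
\begin{equation}
(x,a)\mapsto\Bigl(\frac{x}{\max(1/2,\abs{x})},\frac{a}{\abs{a}}\Bigr),
\qquad x\in\R^n,\ a\in\R^n\setminus\{0\}.
\end{equation}
This does not change the right-hand side.
It does not change the left-hand side either, since the new integrand vanishes for $\abs{x}>1/2$ and is a pullback by a dilation for $\abs{x}<1/2$.
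The first and mixed derivatives of the new functions are locally bounded.
They are homogeneous in~$a$, and also in~$x$ when $\abs{x}>1/2$.
Thus almost every point of $M\times\bM$ and almost every point of $\bM\times\bM$ is a Lebesgue point for them.
Mollification in~$\R^{2n}$ and bounded convergence give the identity for~$\Psi$.

By~\eqref{eq:fourpoint} we have $\rho^2\in\mathcal A$.
Hence $\rho_\delta\coloneqq(\rho^2+\delta^2)^{1/2}$ is in~$\mathcal A$ for $\delta>0$, and
\begin{equation}
\der_a\der_x\rho_\delta=\frac{\der_a\der_x(\rho^2)}{2\rho_\delta}-\frac{\der_a(\rho^2)\wedge\der_x(\rho^2)}{4\rho_\delta^3}.
\end{equation}
This is bounded by $C\abs{x-a}^{-1}$ and tends to~$\Omega$ almost everywhere as $\delta\to0$.
The same holds on $\bM\times\bM$.
Since $\abs{x-a}^{2-n}$ is integrable on both sets, dominated convergence gives~\eqref{eq:stokes}.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lma:pestov}]
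In this proof constants may depend on~$f$ and~$h$.

\emph{The transport equation.}
The function $\rho(x,a)\int_0^1f(\gamma_{ax}(t))\,\der t$ is clearly Lipschitz.
For two geodesics~$\gamma$ and~$\sigma$, integration by parts gives
\begin{multline}
\int_\gamma h-\int_\sigma h=\bigl[(h\circ\sigma)\cdot(\gamma-\sigma)\bigr]_0^1\\
+\int_0^1\bigl((h\circ\gamma-h\circ\sigma)\cdot\dot\gamma-(h\circ\sigma)'\cdot(\gamma-\sigma)\bigr)\,\der t,
\end{multline}
which is bounded by $C\sup\abs{\gamma-\sigma}$.
Hence~$u$ is Lipschitz.

Suppose that $x\in M_0$ and that $u(\cdot,a)$ is differentiable at~$x$.
We have
\begin{equation}
u(x,a)-u(\gamma_{xa}(t),a)=t\rho(x,a)f(x)+h_x(x-\gamma_{xa}(t))+O(t^2)
\end{equation}
and $x-\gamma_{xa}(t)=t\rho(x,a)v(x,a)+o(t)$.
Therefore
\begin{equation}
\label{eq:transport}
\ip{\der_xu-h}{\theta}_g=f\quad\text{almost everywhere on }M\times\bM.
\end{equation}

\emph{Mollification in the boundary point.}
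Let $k_\eps(a,a')\ge0$ be a smooth rotation invariant kernel on $\bM\times\bM$, supported in $\{\abs{a-a'}\le\eps\}$, with $\int k_\eps\,\der a'=1$ and $\int\abs{\der_ak_\eps}\,\der a'\le C/\eps$.
The function $u_\eps(x,a)\coloneqq\int k_\eps(a,a')u(x,a')\,\der a'$ is in~$\mathcal A$, and we apply lemma~\ref{lma:stokes} to it.
The mollification commutes with~$\der_b$ and with rotations of~$a$.
Thus on $\bM\times\bM$ the differentials~$\der u_\eps$ are uniformly bounded and tend to~$\der w$ in measure.
The right-hand side of~\eqref{eq:stokes} therefore tends to the integral on the right of~\eqref{eq:pestov}.

\emph{Computation on a fiber.}
Fix $x\in M_0$ so that~\eqref{eq:transport} holds for almost every~$a$.
Then $f=f(x)$ is a number, and inner products are taken with respect to~$g(x)$.
Put $q(a)\coloneqq\der_xu(x,a)-h_x$ and let~$q_\eps$ be its mollification.
The fiber integral of $h_x\wedge\der_aq_\eps\wedge\Omega^{n-2}$ vanishes by Stokes' theorem.
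So for almost every~$x$ the fiber integral on the left of~\eqref{eq:stokes} is
\begin{equation}
E_\eps(x)\coloneqq\int_{\bM}q_\eps\wedge\der_aq_\eps\wedge\Omega^{n-2}.
\end{equation}

Decompose $q_\eps=f_\eps\theta+\beta_\eps$ with $\beta_\eps\perp\theta$.
Both~$f_\eps$ and~$\beta_\eps$ are Lipschitz in~$a$.
By~\eqref{eq:transport}
\begin{equation}
f_\eps(a)-f=\int_{\bM}k_\eps(a,a')\ip{q(a')}{\theta(a)-\theta(a')}\,\der a',
\end{equation}
and so~\eqref{eq:theta-lip} yields
\begin{equation}
\label{eq:commutator}
\abs{f_\eps-f}\le C\eps\abs{x-a}^{-1}
\quad\text{and}\quad
\abs{\der_af_\eps}\le C\abs{x-a}^{-1}.
\end{equation}
As~$x$ is an interior point, $\der_af_\eps\to0$ weakly in $L^2(\bM)$.
Moreover,~$f_\eps$ and~$\beta_\eps$ are uniformly bounded, and they tend to~$f$ and~$\beta$ almost everywhere.

We have $\der_aq_\eps=\der_af_\eps\wedge\theta+f_\eps\Omega+\der_a\beta_\eps$.
Hence the integrand of~$E_\eps$ is
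\begin{multline}
\label{eq:expand}
f_\eps^2\,\theta\wedge\Omega^{n-1}
+f_\eps\beta_\eps\wedge\Omega^{n-1}
+\beta_\eps\wedge\der_a\beta_\eps\wedge\Omega^{n-2}\\
+(f_\eps\theta\wedge\der_a\beta_\eps+\der_af_\eps\wedge\theta\wedge\beta_\eps)\wedge\Omega^{n-2}.
\end{multline}
Let~$\iota$ denote the interior product and let $B=\beta_\eps^\sharp$.
Differentiating $\abs{\theta}_g^2=1$ and $\ip{\beta_\eps}{\theta}=0$ in~$a$ gives
\begin{equation}
\iota_v\Omega=0\quad\text{and}\quad\iota_v\der_a\beta_\eps=-\iota_B\Omega.
\end{equation}
Any form~$\Phi$ of degree~$n$ in~$x$ satisfies $\Phi=\theta\wedge\iota_v\Phi$.
In particular $\beta_\eps\wedge\Omega^{n-1}=0$.
Applying~$\iota_B$ to this identity gives
\begin{equation}
\frac{\abs{\beta_\eps}_g^2}{n-1}\Omega^{n-1}
=\beta_\eps\wedge\iota_B\Omega\wedge\Omega^{n-2}
=\iota_v(\beta_\eps\wedge\der_a\beta_\eps\wedge\Omega^{n-2}).
\end{equation}
Thus the second term of~\eqref{eq:expand} vanishes and the third is $(n-1)^{-1}\abs{\beta_\eps}_g^2\,\theta\wedge\Omega^{n-1}$.
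The last two terms differ by $\der_a(f_\eps\theta\wedge\beta_\eps)\wedge\Omega^{n-2}$, so they have the same integral.
We have found that
\begin{equation}
\label{eq:fiber}
E_\eps(x)=\int_{\bM}\Bigl(f_\eps^2+\frac{\abs{\beta_\eps}_g^2}{n-1}\Bigr)\theta\wedge\Omega^{n-1}
+2\int_{\bM}\der_af_\eps\wedge\theta\wedge\beta_\eps\wedge\Omega^{n-2}.
\end{equation}

\emph{The limit.}
The last integral tends to zero, because $\der_af_\eps\to0$ weakly and $\beta_\eps\to\beta$ strongly in $L^2(\bM)$.
By~\eqref{eq:omega},~\eqref{eq:commutator} and~\eqref{eq:fiber} we have $\abs{E_\eps(x)}\le C\int_{\bM}\abs{x-a}^{1-n}\,\der a$, which is integrable over~$M$.
Dominated convergence and~\eqref{eq:liouville} show that the left-hand side of~\eqref{eq:stokes} tends to
\begin{equation}
\pm(n-2)!\int_{M\times\bM}\bigl((n-1)f^2+\abs{\beta}_g^2\bigr)\,\der\mu.
\end{equation}
Since~$\mu$ projects to $\omega\,\der V_g$, this proves~\eqref{eq:pestov}.
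\end{proof}

\subsection{Estimates for the integral function}

We need a homotopy formula.
Let~$P$ be either~$M$ or~$\bM$.
If~$\chi$ and~$\psi$ are Lipschitz on $P\times[0,1]$ and $\psi(\cdot,0)$ is constant, then for each $t\in(0,1]$
\begin{equation}
\der\int_0^t\chi\,\partial_s\psi\,\der s
=\chi(\cdot,t)\,\der\psi(\cdot,t)-\int_0^t\iota_{\partial_s}(\der\chi\wedge\der\psi)\,\der s
\end{equation}
almost everywhere on~$P$.
For smooth functions this is an integration by parts in~$s$, with the extra term $-\chi(\cdot,0)\,\der\psi(\cdot,0)$ in general.
Under mollification all the terms converge as distributions.

Let~$f$ and~$h$ be smooth, fix $a\in\bM$, and define on $P\times[0,1]$ the two-form
\begin{equation}
\eta\coloneqq\der(f\circ c)\wedge\der(\rho\circ c)+c^*\der h.
\end{equation}
Since
$u\circ c_t=\int_0^t\bigl((f\circ c)\,\partial_s(\rho\circ c)+(h_i\circ c)\,\partial_sc^i\bigr)\,\der s$,
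the homotopy formula gives
\begin{equation}
\label{eq:homotopy}
\der(u\circ c_t)-(f\circ c_t)\,\der(\rho\circ c_t)-c_t^*h=-\int_0^t\iota_{\partial_s}\eta\,\der s
\end{equation}
almost everywhere on~$P$.

\begin{proof}[Proof of lemma~\ref{lma:estimates}]
For smooth~$f$ and~$h$ write $G\coloneqq\abs{\der f}+\abs{\der h}$.

\ref{it:beta}
We have $\rho\circ c=s\rho$, $\abs{\partial_sc}\le C\rho$ and $\abs{\der c_s}\le C$.
Hence $\abs{\iota_{\partial_s}\eta}\le C\rho\,G\circ c$.
Formula~\eqref{eq:homotopy} with $P=M$ and $t=1$ gives $\abs{\beta}\le C\,TG$, and lemma~\ref{lma:measure}\ref{it:hls} applies.

\ref{it:bdy}
We first show that smooth~$f$ and~$h$ satisfy
\begin{equation}
\label{eq:L1}
\norm{\der_bw\wedge\Omega^{n-2}}_{L^1(\bM\times\bM)}
\le C\bigl(\norm{f}_{L^1(\bM)}+\norm{h}_{L^1(\bM)}+\norm{G}_{L^1(M)}\bigr).
\end{equation}
Fix~$a$ as in lemma~\ref{lma:directions}\ref{it:zeta}.
Up to constant factors, the components of $\der_bw\wedge\Omega^{n-2}$ are the forms $\der_bw\wedge Z$ on~$\bM$, where~$Z$ is a wedge product of $n-2$ of the forms $\der_b\zeta_i$.
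(If $n=2$, then $Z=1$.)
Formula~\eqref{eq:homotopy} with $P=\bM$ and $t=1$ gives
\begin{equation}
\der_bw\wedge Z=(f\,\der_b\rho+h)\wedge Z-\int_0^1\iota_{\partial_s}(\eta\wedge Z)\,\der s.
\end{equation}
The first term is bounded by $C(\abs{f}+\abs{h})\abs{b-a}^{2-n}$.
Since $\zeta(b)=\zeta(c(b,s))$, we may apply~\ref{l1} to~$\rho$ and to each~$\zeta_i$.
This bounds the $n$-form $\eta\wedge Z$ on $\bM\times[0,1]$ by
\begin{equation}
\abs{\eta\wedge Z}\le C\,(G\circ c)\,\abs{c-a}^{2-n}\abs{\det\der c}.
\end{equation}
We have $c(b,s)=\Gamma_a(sb)$, so lemma~\ref{lma:degree}\ref{it:mult} and the area formula yield
\begin{equation}
\int_{\bM}\abs{\der_bw\wedge Z}
\le C\int_{\bM}\frac{\abs{f}+\abs{h}}{\abs{b-a}^{n-2}}\,\der b
+C\int_M\frac{G(y)}{\abs{y-a}^{n-2}}\,\der y.
\end{equation}
The integral $\int_{\bM}\abs{y-a}^{2-n}\,\der a$ is bounded uniformly in $y\in M$.
Integration over~$a$ gives~\eqref{eq:L1}.

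By~\eqref{eq:L1} the forms $\der_bw_k\wedge\Omega^{n-2}$ have a limit~$\Theta$ in~$L^1$.
Let $\tilde w_k\coloneqq\arctan w_k$.
Since $(1+w_k^2)^{-1}\to1$ boundedly in measure, also $\der_b\tilde w_k\wedge\Omega^{n-2}\to\Theta$ in~$L^1$.
Let~$\chi$ be a smooth form of degree one in~$a$ and zero in~$b$, supported away from the diagonal.
Stokes' theorem in~$b$, applied for almost every fixed~$a$, gives
\begin{equation}
\int\der_b\tilde w_k\wedge\chi\wedge\Omega^{n-2}=-\int\tilde w_k\,\der_b\chi\wedge\Omega^{n-2}.
\end{equation}
The right-hand side tends to zero by bounded convergence, so $\Theta=0$.

Finally, $I(f,h)(b,a)=I(f,-h)(a,b)$, and exchanging~$a$ and~$b$ only changes the sign of~$\Omega$.
Hence the claim about~$\der_aw_k$ follows from the one about~$\der_bw_k$.
\end{proof}

\subsection{One-forms in the Pestov identity}

The Pestov identity tells us that $\der_xu=h$ only where the density of~$\mu$ is positive.
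This set need not be open, so we cannot simply apply~$\der_x$ to conclude that~$h$ is closed.
We differentiate along geodesics instead.

\begin{proof}[Proof of lemma~\ref{lma:closed}]
Choose a Borel representative of~$F$ and write $\beta_k=\beta(0,h_k)$.
By lemma~\ref{lma:measure}\ref{it:hls} we may pass to a subsequence so that for almost every~$a$ both~$\beta_k$ and $T\abs{\der h_k-F}$ tend to zero in $L^1(\mu_a)$.
Fix such a point~$a$ for which lemma~\ref{lma:measure}\ref{it:contract} holds.

Let $0<t\le1$.
As~$\der c_t$ is invertible $\mu_a$-almost everywhere,~\ref{l2} and~\eqref{eq:homotopy} give
\begin{equation}
c_t^*\beta_k=-\int_0^t(\der h_k)_{c_s(x)}(\partial_sc,\der c_s\,\cdot\,)\,\der s
\quad\text{for $\mu_a$-almost every }x.
\end{equation}
The left-hand side tends to zero in $L^1(\mu_a)$ by~\eqref{eq:contract}.
Replacing~$\der h_k$ by~$F$ changes the right-hand side by at most $C\,T\abs{\der h_k-F}$.
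Therefore
\begin{equation}
\int_0^tF_{c_s(x)}(\partial_sc,\der c_s\,\cdot\,)\,\der s=0
\end{equation}
for $\mu_a$-almost every~$x$ and all rational~$t$.
So the integrand vanishes almost everywhere with respect to $\der\mu_a\,\der s$.

For almost every $(x,s)$ in the same sense,~$\der c_s$ is invertible and $c_s(x)\in M_0$.
At such points $\partial_sc=\rho(x)v(c_s(x),a)$ by the definition of~$v$.
Hence the function $\psi\coloneqq\min(1,\abs{\iota_vF})$ satisfies $\psi\circ c_s=0$ in $L^1(\mu_a)$ for almost every~$s$.

On the other hand, $\psi\circ c_s\to\psi$ in $L^1(\mu_a)$ as $s\to1$.
This is clear for continuous functions, and it extends to all of $L^1(\mu_a)$ by density and~\eqref{eq:contract}.
Thus $\iota_vF=0$ holds $\mu$-almost everywhere.
For almost every~$x$ we apply~\eqref{eq:degree} to the function $V\mapsto\abs{\iota_VF_x}$ on~$S_xM$ and conclude that $F_x=0$.
\end{proof}

\section{Lemmas on simplicity}
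\label{sec:simplicity}

It remains to prove the two lemmas of section~\ref{sec:second}.
In this section constants may depend on the metric.

\begin{proof}[Proof of lemma~\ref{lma:selection}]
Let~$\gamma$ be a geodesic from~$x$ to~$y$ of length $\ell>0$, and let $0<t<1$.
Write $r=\rho(x,\cdot)$.
On $\{r\ge t\ell\}$ define
\begin{equation}
\pi(z)\coloneqq\sigma_{xz}(t\ell/r(z)).
\end{equation}
By~\eqref{eq:selection} this map is Lipschitz and constant along the chosen geodesics.
Let~$\psi$ be one of the components of~$\pi$ or of~$-\pi$.

Let~$z$ be an interior point with $r(z)>t\ell$ at which~$r$ and~$\psi$ are differentiable.
The Cauchy--Schwarz argument in the proof of lemma~\ref{lma:directions}\ref{it:log} shows that $\abs{\nabla r}_g=1$ at~$z$ and that~$\sigma_{xz}$ arrives there with velocity $r\nabla r$.
Hence $\ip{\nabla\psi}{\nabla r}_g=0$.
For $\delta>0$ we get
\begin{equation}
\abs{\nabla(r+\delta\psi)}_g\le1+A\delta^2\quad\text{almost everywhere on }\{r>t\ell\},
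\end{equation}
with~$A$ independent of~$\delta$.
Since~$g$ is continuous, the increment of $r+\delta\psi$ along any curve in $\{r>t\ell\}$ is at most $1+A\delta^2$ times its length.
Along $\gamma|_{(t,1]}$ the increment of~$r$ equals the length, and so
\begin{equation}
\psi(y)-\psi(\gamma(t))\le A\ell\delta.
\end{equation}
Letting $\delta\to0$ gives $\pi(y)=\pi(\gamma(t))$, which means that $\sigma_{xy}(t)=\gamma(t)$.
\end{proof}

\begin{proof}[Proof of lemma~\ref{lma:c11}]
By~\ref{b3} the function~$\tau$ is bounded and continuous, and it is locally Lipschitz where it is positive.
It vanishes on strictly outward vectors and hence on vectors tangent to~$\bM$.
This proves the first claim.
For the rest we extend~$g$ to a~$C^{1,1}$ metric on~$\R^n$ that is Euclidean outside a compact set.

\emph{Index forms.}
Let $r>0$ and $y\in C_c^\infty((0,r);\R^{n-1})$.
Let~$\chi$ be a Lipschitz function with small compact support in $\{z\in\partial_{\mathrm{in}}SM:\tau(z)>r\}$.
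Choose a Lipschitz orthonormal frame of~$N$ near this support and extend it by parallel transport to a frame $E_i(z,s)$.
The section
\begin{equation}
W(\varphi_s(z))\coloneqq\chi(z)y^i(s)E_i(z,s)
\end{equation}
is Lipschitz and compactly supported in the interior of~$SM$, so it lies in $H^1_0(N,X)$.
Apply~\ref{b1} and~\eqref{eq:santalo} to~$W$.
Letting~$\chi$ vary, and letting $(r,y)$ run through a countable dense family, we find that along almost every maximal unit speed trajectory
\begin{equation}
\mathcal I(Z)\coloneqq\int\bigl(\abs{Z'}_g^2-\ip{RZ}{Z}_g\bigr)\,\der s\ge\eps\int\abs{Z}_g^2\,\der s
\end{equation}
for all normal fields $Z\in H^1_0$.
As~$R$ is bounded, it follows that $\norm{Z'}_{L^2}^2\le C\,\mathcal I(Z)$.

\emph{Jacobi fields.}
By~\eqref{eq:santalo}, the Christoffel symbols are differentiable at almost every point of almost every trajectory.
Dominated convergence and Gr\"onwall's inequality show that the flow is differentiable along such a trajectory, and that its derivative solves the linearized equation.
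This is the Jacobi equation $Y''+RY=0$.

Let~$Y$ be a normal Jacobi field with $Y(0)=0$ on a segment $[0,r]$ of a trajectory with both of these properties.
Let~$V$ be the parallel field with $V(r)=Y(r)$, and put $Z=Y-(s/r)V$.
Then
\begin{equation}
\mathcal I(Z)=\int_0^r\frac sr\ip{RV}{Z}_g\,\der s\le C\abs{Y(r)}\,\norm{Z'}_{L^2}.
\end{equation}
Hence $\abs{Y}\le C\abs{Y(r)}$ on $[0,r]$, and the same bound holds for~$Y''$.
Taylor's formula gives $r\abs{Y'(0)}\le C\abs{Y(r)}$.

\emph{The exponential map.}
For $x\in\inte M$ let~$D_x$ be the open set of vectors~$V$ with $\exp_x(tV)\in\inte M$ for all $t\in[0,1]$.
The map $\exp_x\colon D_x\to\inte M$ is $C$-Lipschitz and, by~\ref{b2}, bijective.
It is a homeomorphism by invariance of domain.
By the previous step, for almost every~$x$ the bound $\abs{(\der\exp_x)^{-1}}\le C$ and the Gauss lemma hold almost everywhere on~$D_x$.

For such~$x$ the map~$\exp_x$ is quasiconformal.
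The inverse of a quasiconformal map is in $W^{1,n}_{\mathrm{loc}}$~\cite{Vai71}, and here its derivative is bounded by~$C$.
Since the ball is convex, the inverse extends to a $C$-Lipschitz map~$\log_x$ on~$M$.
By the Gauss lemma the function $y\mapsto\abs{\log_xy}_{g(x)}$ has unit gradient almost everywhere, so $\abs{\log_xy}_{g(x)}\le\rho(x,y)$.
Therefore
\begin{equation}
\sigma_{xy}(t)\coloneqq\exp_x(t\log_xy)
\end{equation}
is a geodesic in~$M$ from~$x$ to~$y$, and $\log_x\sigma_{xy}(t)=t\log_xy$.

An arbitrary $x\in M$ is a limit of such points.
The Arzel\`a--Ascoli theorem produces a $C$-Lipschitz map~$\log_x$ for which the last two statements remain true.
As~$\exp_x$ and~$\log_x$ are uniformly Lipschitz, the curves~$\sigma_{xy}$ satisfy~\eqref{eq:selection}.
\end{proof}

\end{document}
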